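\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Km}{\operatorname{Km}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\perf}{{\operatorname{perf}}}
\newcommand{\alg}{{\operatorname{alg}}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dra}{\dashrightarrow}

\begin{document}

\title{Kummer varieties as Frobenius retracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

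\begin{abstract}
Let $A$ be a supersingular abelian variety in any characteristic $p>0$.
We show that some power of the Frobenius map of the Kummer variety $A/\{\pm1\}$
factors rationally through a projective space. Thus one rational map parametrizes
the points of a dense open set over all perfect fields at once, and $R$-equivalence
over perfect fields is trivial on supersingular K3 surfaces with Artin invariant $\sigma\leq 2$.
For each $p$ we also obtain purely inseparable parametrizations in an explicit
arithmetic progression of dimensions. The rational curves that we use are twisted
forms of the additive group.
\end{abstract}

\maketitle
\tableofcontents

%===========================================================
\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$.
For odd $p$, Shioda \cite{Shioda 1977} proved that the Kummer surface $X=\Km(A)$ is unirational
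precisely when the abelian surface $A$ is supersingular.
It is conjectured that all supersingular K3 surfaces are unirational.
Rudakov and Shafarevich \cite{Rudakov; Shafarevich 1979} proved this for $p=2$,
and Zou \cite{Zou 2026} recently did so for Artin invariant $\sigma\leq 9$.

Unirationality produces many rational points, but it does not describe them all.
A dominant map $\PP^2\dra X$ reaches all points of a dense open set over every perfect field
only if it is \emph{purely inseparable}. Such maps exist in characteristic two.
For example, the Kummer surfaces $\Km(C\times C)$ of Kond\=o and Schr\"oer \cite{Kondo; Schroeer 2019}
have one by construction, since they come from infinitesimal quotients of a product of rational cuspidal curves.
In odd characteristic, Katsura and Sch\"utt \cite{Katsura; Schuett 2020} found parametrizations of degree $p$
for all supersingular Kummer surfaces with $p\not\equiv 1$ modulo $12$, and for one surface with $p=13$.

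The purpose of this paper is to parametrize the points of supersingular Kummer varieties
with no condition on the prime or on the dimension. For this we allow more parameters than the dimension.
Call a variety $X$ a \emph{Frobenius retract of $\PP^N$} if some iterated Frobenius map has a factorization
$$
X^{(1/q)}\dra\PP^N\dra X.
$$
For $q=1$ this is Saltman's retract rationality \cite{Saltman 1984}, which no K3 surface has.
For odd $p$ let $\gamma(p)$ be the largest power of two dividing $(p-1)/2$, and put $\gamma(2)=1$.

\begin{maintheorem}
(See Thm.\ \ref{kummer inseparable} and \ref{kummer retract})
Let $A$ be a supersingular abelian variety of dimension $g\geq 1$.
Then $A/\{\pm1\}$ is a Frobenius retract of $\PP^N$ for every multiple $N\geq g$ of $\gamma(p)$.
If $\gamma(p)$ divides $g$, there is a purely inseparable dominant map $\PP^g\dra A/\{\pm1\}$.
\end{maintheorem}

For $A=E^g$ this says that a supersingular elliptic curve has a generic quadratic twist with $g$ marked points.
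It lives over a rational function field, and the twists over perfect fields with $g$ points in general position
are its specializations. For surfaces we obtain an arithmetic characterization of supersingularity:

\begin{maintheorem}
(See Thm.\ \ref{characterization})
For a Kummer surface $X=\Km(A)$ in odd characteristic, these three conditions are equivalent:
\begin{enumerate}
\item The K3 surface $X$ is supersingular.
\item It is a Frobenius retract of some projective space.
\item For every perfect field $K\supset k$, all points of $X(K)$ are $R$-equivalent.
\end{enumerate}
\end{maintheorem}

The proof starts from the curve $\Gamma$ with equation $y^2=z^p-z$. The quotient of $\Gamma^N$ by the diagonal
involution is fibered over $\PP^{N-1}$ in one-dimensional unipotent groups, which become affine lines over perfect fields.
This fibration descends to symmetric powers, hence to Kummer varieties of jacobians.
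After adding elliptic factors, every supersingular abelian variety is related to such a product of jacobians
by purely inseparable isogenies.

The fibration is modelled on the pencil of rational curves that Shioda \cite{Shioda 1974} found on the Fermat
surface of degree $p+1$. Twisting a supersingular elliptic curve by supersingular hyperelliptic curves goes back to Tate and
Shafarevich \cite{Tate; Shafarevich 1967}, and fiber products of Artin--Schreier covers were used by
van der Geer and van der Vlugt \cite{van der Geer; van der Vlugt 1995} to construct supersingular curves.

The method needs an abelian variety. It does not decide whether supersingular K3 surfaces with $\sigma\geq 3$
are Frobenius retracts, and it leaves the unirationality conjecture for $\sigma=10$ open.

\medskip
Here is the plan. Section \ref{Retracts} gives a criterion for Frobenius retracts, and
Section \ref{Unipotent} introduces the unipotent group schemes.
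In Section \ref{Diagonal} we find them as fibers on quotients of $\Gamma^N$.
Kummer varieties are treated in Section \ref{Kummer}, and rational points in Section \ref{Points}.
Section \ref{Odd} carries the result over to automorphisms of odd prime order.

%===========================================================
\section{Frobenius retracts}
\label{Retracts}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and all fields contain $k$ unless stated otherwise.
A \emph{variety} is an integral separated $k$-scheme of finite type.
For a power $q$ of $p$ we write $X^{(1/q)}\ra X$ for the iterated relative Frobenius map with target $X$.
It is locally given by the inclusion $R\subset R^{1/q}$.

A variety $Y$ is \emph{purely inseparably unirational} if there is a dominant map $\PP^N\dra Y$
that induces a finite purely inseparable extension of function fields.
Equivalently, there is a $k$-isomorphism of perfect closures
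$$
k(Y)^\perf\simeq k(t_1,\ldots,t_N)^\perf.
$$
Indeed, such an isomorphism embeds $k(Y)$ into some $k(t_1^{1/q},\ldots,t_N^{1/q})$.

We call $X$ a \emph{Frobenius retract of $\PP^N$} if there are a power $q$ of $p$, dense open sets $U\subset X$ and $V\subset\PP^N$,
and morphisms
\begin{equation}
\label{retract}
U^{(1/q)}\stackrel{s}{\lra} V\stackrel{r}{\lra} X
\end{equation}
whose composition is the Frobenius map onto $U$. This is a birational property.
For any field $F$, a homomorphism $R\ra F$ extends to $R^{1/q}\ra F^{1/q}$. Therefore
\begin{equation}
\label{points}
U(F)\subset r(V(F^{1/q})).
\end{equation}
In particular, $r$ reaches every $F$-point of $U$ if $F$ is perfect.

\begin{proposition}
\label{criterion}
Let $f:Y\ra X$ be a morphism of varieties, where $Y$ is purely inseparably unirational of dimension $N$.
Suppose there are morphisms $s_\lambda:X\ra Y$, $\lambda\in\Lambda$ such that
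each $f\circ s_\lambda$ is dominant and purely inseparable, and the union of the $s_\lambda(X)$ is dense in $Y$.
Then $X$ is a Frobenius retract of $\PP^N$.
\end{proposition}

\proof
A purely inseparable parametrization of $Y$ restricts to a finite universal homeomorphism $V\ra Y_0$
between dense open sets $V\subset\PP^N$ and $Y_0\subset Y$.
It is bijective on points with values in a perfect field. Let $r:V\ra X$ be its composition with $f$.

Put $\Omega=k(X)^\perf$ and let $\eta\in X(\Omega)$ be the tautological point.
Choose $\lambda$ such that $s_\lambda(X)$ meets $Y_0$. Then $s_\lambda$ sends the generic point of $X$ into $Y_0$.
Since $f\circ s_\lambda$ is purely inseparable, we have $\eta=f(s_\lambda(\eta'))$ for some $\eta'\in X(\Omega)$
supported at the generic point. Lifting $s_\lambda(\eta')$ gives a point $v\in V(\Omega)$ with $r(v)=\eta$.
Its coordinates lie in some $k(X)^{1/q}$, which is the function field of $X^{(1/q)}$.
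So $v$ spreads out to a morphism $s$ as in \eqref{retract}.
\qed

\medskip
If $X$ is a K3 surface, then $q=1$ is impossible. A non-zero global $2$-form $\omega$ pulls back to a
global $2$-form on $\PP^N$, so $r^*(\omega)=0$, and $r\circ s$ cannot be an open embedding.

%===========================================================
\section{Some unipotent group schemes}
\label{Unipotent}

Let $K$ be a field and $q=p^\nu$ with $\nu\geq 1$. For vectors $a,b\in K^n$ consider the closed subscheme
$T_{a,b}\subset\AA^{n+1}_K$ defined by
$$
z_i^q-z_i=a_ix+b_i,\qquad 1\leq i\leq n.
$$
For $b=0$ this is a subgroup scheme $U_a\subset\GG_a^{n+1}$, and $T_{a,b}$ is a torsor under $U_a$.
The coordinate $x$ turns $U_a$ into an \'etale Galois covering of $\AA^1_K$ with group $\FF_q^n$.
Thus $U_a$ is smooth, unipotent and one-dimensional.

\begin{proposition}
\label{affine line}
Suppose $a_1,\ldots,a_n$ are linearly independent over $\FF_q$.
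Then $T_{a,b}$ becomes isomorphic to the affine line over $K^\perf$.
\end{proposition}

\proof
We first check that $U_a\otimes K^\alg$ is connected. Otherwise the stabilizer of a connected component
is a proper subgroup of $\FF_q^n$, and is contained in the kernel of a non-zero homomorphism $\chi:\FF_q^n\ra\FF_p$.
The $\FF_p$-torsor over the affine line induced by $\chi$ then has a section.
Write $\chi(z)=\Tr_{\FF_q/\FF_p}(\sum c_iz_i)$ with $c_i\in\FF_q$ not all zero.
The induced torsor has coordinate $w=\sum_{j=0}^{\nu-1}(\sum_i c_iz_i)^{p^j}$ and equation
$$
w^p-w=\Big(\sum c_ia_i\Big)x.
$$
The right side has degree one in $x$, so there is no solution $w\in K^\alg[x]$. This is a contradiction.

Over a perfect field, a smooth connected unipotent group of dimension one is isomorphic to $\GG_a$
(\cite{Springer 1998}, Section 14.3), and every $\GG_a$-torsor over a field is trivial.
\qed

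\medskip
The passage to $K^\perf$ is essential. For $q=3$ and $a=(1,t^2)$ over $K=k(t)$, the group $U_a$ is the affine cubic
$z_2^3-z_2=t^2(z_1^3-z_1)$. Its closure in the plane is a twisted form of the rational cuspidal curve.

%===========================================================
\section{Diagonal actions on powers of a curve}
\label{Diagonal}

Fix a power $q>1$ of $p$, a prime $\ell\neq p$, and a divisor $m$ of $q-1$ that is prime to $\ell$.
Let $\Gamma$ be the smooth projective curve with affine equation
$$
y^\ell=z^q-z.
$$
It has a single point at infinity, and its genus is $(\ell-1)(q-1)/2$.
At the origin $y=z=0$ the function $y$ is a uniformizer.
The groups $G=\mu_\ell$ and $\mu_m\subset\FF_q^\times$ act by
$$
\zeta\cdot(y,z)=(\zeta y,z)\quad\text{and}\quad \xi\cdot(y,z)=(\xi y,\xi^\ell z),
$$
and these actions commute. Put $C=\Gamma/\mu_m$ and let $J$ be its jacobian, with the induced action of $G$.
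Since $C/G$ is rational, the elements of $G$ sum to zero on $J$.

\begin{lemma}
\label{jacobian}
The curve $C$ has genus $\gamma=(\ell-1)(q-1)/2m$. If $\ell$ divides $q+1$, then $J$ is supersingular.
\end{lemma}

\proof
Each $\xi\neq 1$ has $\xi^\ell\neq 1$, so it fixes exactly the origin and the point at infinity.
The Hurwitz formula gives $2g(\Gamma)-2=m(2\gamma-2)+2(m-1)$, that is, $g(\Gamma)=m\gamma$.
If $\ell$ divides $q+1$, then $\Gamma$ is dominated by the Hermitian curve $y^{q+1}=z^q-z$.
Over $k$ this is the Fermat curve of degree $q+1$, whose jacobian is supersingular \cite{Shioda; Katsura 1979}.
\qed

\medskip
The next statement is the geometric heart of the paper. It holds whether or not $J$ is supersingular.

\begin{theorem}
\label{jacobian quotient}
For each $n\geq 1$, the quotient $J^n/G$ by the diagonal action is purely inseparably unirational.
\end{theorem}

\proof
Set $N=\gamma n$ and $F=k(\Gamma^N)=k(y_1,z_1,\ldots,y_N,z_N)$. Divide the factors into $n$ blocks of size $\gamma$.
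The group
$$
H=(\mu_m^\gamma\rtimes S_\gamma)^n
$$
acts on $\Gamma^N$ with quotient $(\Sym^\gamma C)^n$, and it commutes with the diagonal action of $G$.
The Abel map $\Sym^\gamma C\ra J$ based at infinity is birational and $G$-equivariant.
Hence the function field of $J^n/G$ is
$$
L=F^{G\times H}.
$$
We shall exhibit $L$ as the function field of a geometrically rational curve with a rational point, over a rational base.

We begin with the quotient by $G$. Put $t_i=y_i/y_1$ and $x=y_1^\ell$, and let $K=k(t_2,\ldots,t_N)$.
The subfield $K(x,z_1,\ldots,z_N)$ consists of $G$-invariants, and $F$ arises from it by adjoining an $\ell$-th root of $x$.
So it equals $F^G$. The element $x$ is transcendental over $K$, and
$$
z_i^q-z_i=t_i^\ell x,\qquad 1\leq i\leq N.
$$
The entries of $a=(1,t_2^\ell,\ldots,t_N^\ell)$ are linearly independent over $\FF_q$.
By Proposition \ref{affine line}, the curve $U_a$ over $K$ is geometrically an affine line.
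Its function field is $F^G$, and consequently
\begin{equation}
\label{rational fiber}
F^G\otimes_K K^\alg\simeq K^\alg(u)
\end{equation}
for an indeterminate $u$.

Next we determine the base. The group $H$ acts linearly on $y_1,\ldots,y_N$, and therefore preserves $K$.
The ring $k[y_1,\ldots,y_N]^H$ is a polynomial ring $k[e_1,\ldots,e_N]$, whose generators are the elementary symmetric functions
in the $y_i^m$, formed block by block. Write $\deg(e_j)=md_j$, with the numbering chosen so that $d_1=1$.
The field $K_0=K^H$ consists of the $H$-invariant rational functions that are homogeneous of degree zero. Thus
$$
K_0=k(e_2/e_1^{d_2},\ldots,e_N/e_1^{d_N})
$$
is purely transcendental over $k$. It is contained in $L$, which has transcendence degree one over it.
Let $D$ be the regular projective curve over $K_0$ with function field $L$.

We claim that $D$ has a rational point. Let $o\in\Gamma^N$ be the point all of whose components are the origin.
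It is fixed by $G\times H$, and $y_1,\ldots,y_N$ are regular parameters at $o$.
The order of vanishing at $o$ is a discrete valuation $v$ of $F$ that is invariant under $G\times H$.
It is trivial on $K$, and $K$ maps isomorphically and equivariantly onto its residue field.
So the residue of each element of $L$ that is integral for $v$ lies in $K^H=K_0$.
The restriction of $v$ to $L$ is non-trivial, because $F$ is finite over $L$. It therefore defines a point in $D(K_0)$.

A regular curve is smooth at a rational point, so $D$ is geometrically integral.
The field $K^\alg$ is also an algebraic closure of $K_0$, and we obtain a homomorphism of fields
$$
L\otimes_{K_0}K^\alg\lra F^G\otimes_KK^\alg
$$
over $K^\alg$. By \eqref{rational fiber} and L\"uroth's Theorem, its source is a rational function field.
Thus the normalization of $D\otimes K_0^\perf$ is a smooth curve of genus zero.
It has a rational point, hence is a projective line. This shows that $L^\perf$ is the perfect closure of a rational function field
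in one variable over $K_0$, and hence of one in $N$ variables over $k$.
\qed

%===========================================================
\section{Supersingular Kummer varieties}
\label{Kummer}

Fix a supersingular elliptic curve $E$. We use three classical facts.
Every supersingular abelian variety of dimension $g$ is isogenous to $E^g$ (Oort \cite{Oort 1974}, Theorem 4.2).
An abelian variety with Frobenius kernel $\alpha_p^g$ is a product of supersingular elliptic curves (Oort \cite{Oort 1975}, Theorem 2).
For $g\geq 2$ all such products are isomorphic to $E^g$ (Deligne, see \cite{Ogus 1979}, Theorem 6.2).

\begin{proposition}
\label{independence}
For supersingular $A$, the perfect closure of the function field of $A/\{\pm1\}$ depends, up to $k$-isomorphism, only on $g=\dim(A)$.
\end{proposition}

\proof
For $g=1$ the quotient is $\PP^1$. Suppose $g\geq 2$ and choose an isogeny $E^g\ra A$.
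Since $E$ has no points of order $p$, the kernel is the product of a local group scheme and a group $M$ of order prime to $p$.
The quotient $E^g/M$ has Frobenius kernel $\alpha_p^g$, so it is isomorphic to $E^g$.
We thus obtain a purely inseparable isogeny $E^g\ra A$. It commutes with the sign involutions, and
the extension between the fields of invariants is again purely inseparable.
\qed

\begin{theorem}
\label{kummer inseparable}
Let $A$ be a supersingular abelian variety whose dimension $g\geq 1$ is divisible by $\gamma(p)$.
Then $A/\{\pm1\}$ is purely inseparably unirational.
\end{theorem}

\proof
By Proposition \ref{independence} it suffices to treat one $A$ in each such dimension.

Suppose first that $p$ is odd. In Section \ref{Diagonal} take $q=p$ and $\ell=2$, and let $m$ be the odd part of $p-1$.
By Lemma \ref{jacobian}, the jacobian $J$ is supersingular of dimension $\gamma(p)$.
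The group $G$ acts on it by $\pm1$, so Theorem \ref{jacobian quotient} applies to $A=J^{g/\gamma(p)}$.

Now let $p=2$. We take $A=E^g$, where $E$ is given by $y^2+y=x^3$ and the sign involution is $(x,y)\mapsto(x,y+1)$.
The field of invariants is generated by $x=x_1$ together with
$$
u_i=x_i+x_1\quad\text{and}\quad w_i=y_i+y_1,\qquad 2\leq i\leq g.
$$
Indeed, these functions are invariant, and adjoining the quadratic element $y_1$ gives all of $k(E^g)$.
We have $w_i^2+w_i=u_ix^2+u_i^2x+u_i^3$. Over $K=k(u_2,\ldots,u_g)^\perf$, the substitution $z_i=w_i+u_i^{1/2}x$ yields
$$
z_i^2+z_i=(u_i^2+u_i^{1/2})x+u_i^3.
$$
The coefficients of $x$ are linearly independent over $\FF_2$. By Proposition \ref{affine line}, the field
$K(x,z_2,\ldots,z_g)$ is a rational function field over $K$, and the assertion follows.
\qed

\medskip
For example, the theorem applies to all $g$ if $p\equiv 3$ modulo $4$, and to all even $g$ if $p\equiv 5$ modulo $8$.
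We now remove the condition on the dimension.

\begin{theorem}
\label{kummer retract}
Let $A$ be a supersingular abelian variety of dimension $g\geq 1$, and let $N\geq g$ be a multiple of $\gamma(p)$.
Then $A/\{\pm1\}$ is a Frobenius retract of $\PP^N$.
\end{theorem}

\proof
Put $c=N-g$. By Theorem \ref{kummer inseparable}, the variety $Y=(A\times E^c)/\{\pm1\}$ is purely inseparably unirational.
The first projection induces $f:Y\ra A/\{\pm1\}$.
Choose a surjective homomorphism $\psi:A\ra E$. For each $\lambda\in\ZZ^c$, the homomorphism
$$
A\lra A\times E^c,\qquad a\longmapsto(a,\lambda_1\psi(a),\ldots,\lambda_c\psi(a))
$$
descends to a section $s_\lambda$ of $f$.
If $a$ is the generic point of $A$, then $\psi(a)$ has infinite order, so its multiples are Zariski dense in $E\otimes k(A)$.
Hence the images of these homomorphisms form a dense subset of $A\times E^c$, and the images of the $s_\lambda$
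form a dense subset of $Y$. Now apply Proposition \ref{criterion}.
\qed

\medskip
Here is the elementary form of the case $A=E^g$.

\begin{corollary}
Let $p$ be odd, let $y^2=P(x)$ be a Weierstrass equation for a supersingular elliptic curve, and let $g\geq 2$.
Then there are $\xi_1,\ldots,\xi_g\in k(t_1,\ldots,t_N)$ and a non-zero polynomial $h\in k[x_1,\ldots,x_g]$ with the following properties:
\begin{enumerate}
\item The products $P(\xi_1)P(\xi_i)$ are squares in $k(t_1,\ldots,t_N)$.
\item If $K$ is perfect and $x\in K^g$ is such that $h(x)\neq 0$ and all $P(x_1)P(x_i)$ are squares in $K$,
then $x=(\xi_1(t),\ldots,\xi_g(t))$ for some $t\in K^N$.
\end{enumerate}
\end{corollary}

\proof
The quotient $E^g/\{\pm1\}$ is birational to the finite covering $X\ra\AA^g$ given by $w_i^2=P(x_1)P(x_i)$ for $2\leq i\leq g$.
Choose maps \eqref{retract} for $X$. After a linear change of coordinates and shrinking, we may assume that $V\subset\AA^N$
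and that $U$ is defined by an inequation $h(x)\neq 0$. Put $\xi_i=r^*(x_i)$ and use \eqref{points}.
\qed

%===========================================================
\section{Characterization with \texorpdfstring{$R$}{R}-equivalence}
\label{Points}

Let $X$ be a projective variety and $K$ a field. Recall that \emph{$R$-equivalence} is the equivalence relation on $X(K)$
generated by identifying $f(0)$ and $f(\infty)$ for all morphisms $f:\PP^1_K\ra X_K$.
The following specialization property is well known, compare Koll\'ar \cite{Kollar 2004}.

\begin{lemma}
\label{specialization}
Let $B\supset k$ be a discrete valuation ring with field of fractions $F$ and residue field $\kappa$.
Then the reduction map $X(F)\ra X(\kappa)$ respects $R$-equivalence.
\end{lemma}

\proof
A morphism $\PP^1_F\ra X$ extends to a scheme $S$ obtained from $\PP^1_B$ by successively blowing up closed points.
The points $0$ and $\infty$ extend to sections of $S$, so it suffices to see that all $\kappa$-points of the closed fiber
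are $R$-equivalent. This holds for $\PP^1_B$. It persists under each blow-up, because maps from $\PP^1_\kappa$ lift, and
the exceptional curve is either a copy of $\PP^1_\kappa$ or has no $\kappa$-points.
\qed

\begin{proposition}
\label{r-trivial}
Let $X$ be smooth, projective and a Frobenius retract of $\PP^N$. Then for every perfect field $K$,
all points of $X(K)$ are $R$-equivalent.
\end{proposition}

\proof
Choose maps \eqref{retract} and a point $v_0\in V(k)$, and put $x_0=r(v_0)$.
It suffices to show, for each scheme point $\xi\in X$, that the tautological point of $X(\kappa(\xi)^\perf)$
is $R$-equivalent to $x_0$. We argue by induction on the codimension of $\xi$.

If $\xi$ is generic, the tautological point lifts to $V$ by \eqref{points}. Join the lift to $v_0$ by a line.
The restriction of $r$ to this line extends to a morphism and gives the equivalence.

Otherwise, divide the regular local ring of $\xi$ by all but one member of a regular system of parameters.
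This gives a discrete valuation ring $B$ with residue field $\kappa(\xi)$, whose field of fractions is $\kappa(\xi')$
for a point $\xi'$ of smaller codimension. By induction there is a chain of rational curves connecting $\xi'$ with $x_0$,
defined over $\kappa(\xi')^{1/q'}$ for some power $q'$ of $p$.
Lemma \ref{specialization} for the discrete valuation ring $B^{1/q'}$ shows that $\xi$ and $x_0$ are $R$-equivalent over $\kappa(\xi)^{1/q'}$.
\qed

\begin{theorem}
\label{characterization}
Let $p$ be odd, and let $X=\Km(A)$ for an abelian surface $A$. The following are equivalent:
\begin{enumerate}
\item The K3 surface $X$ is supersingular, that is, $\rho(X)=22$.
\item It is a Frobenius retract of some $\PP^N$.
\item For every perfect field $K\supset k$, all points of $X(K)$ are $R$-equivalent.
\end{enumerate}
In this case one may take $N=\max(2,\gamma(p))$.
\end{theorem}

\proof
If $X$ is supersingular, so is $A$ (\cite{Shioda 1977}), and Theorem \ref{kummer retract} gives (2) with the stated $N$.
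Proposition \ref{r-trivial} shows that (2) implies (3).
Finally, apply (3) to the algebraic closure of $k(X)$. The generic point is $R$-equivalent to a $k$-point,
so it lies on a rational curve, and $X$ is dominated by a ruled surface.
The difference $b_2-\rho$ vanishes for ruled surfaces and cannot increase on passing to the target of a dominant rational map
(\cite{Shioda 1974}, Section 2). Hence $\rho(X)=22$.
\qed

\begin{corollary}
\label{artin invariant}
In every characteristic $p>0$, each supersingular K3 surface $X$ with Artin invariant $\sigma\leq 2$ satisfies (2) and (3).
Moreover, there is a power $q$ of $p$, depending only on $X$, with the following property.
For the function field $F$ of any curve over $k$ and any finite set $\Sigma$ of places, the closure of
$X(F^{1/q})$ in $\prod_{v\in\Sigma}X(F_v^{1/q})$ contains $\prod_{v\in\Sigma}X(F_v)$.
\end{corollary}

\proof
For odd $p$ the surface is Kummer (Ogus \cite{Ogus 1979}, Theorem 7.10).
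For $p=2$ it is of the form $\Km(C\times C)$ (\cite{Kondo; Schroeer 2019}, Theorem 5.2), hence purely inseparably unirational.
In both cases we have maps \eqref{retract}, and Proposition \ref{r-trivial} applies.

Since $X$ is smooth, $U(F_v)$ is dense in $X(F_v)$, so it is enough to approximate points of $U(F_v)$.
By \eqref{points} they lift to $V(F_v^{1/q})$. The field $F_v^{1/q}$ is the completion of $F^{1/q}$ at the place above $v$.
So the lifts can be approximated simultaneously by points of $V(F^{1/q})$, and we apply the continuous map $r$.
\qed

\medskip
If $k$ is the algebraic closure of $\FF_p$, the maps \eqref{retract} are defined over a finite subfield.
Then $r$ reaches all points of $U$ over each finite extension of that field.

%===========================================================
\section{Quotients by groups of odd order}
\label{Odd}

For odd $\ell$ the number $m$ in Section \ref{Diagonal} may be even, and this makes $J$ as small as possible.
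The role of $\gamma(p)$ is then played by an ideal class group.

\begin{theorem}
Let $\ell$ be an odd prime dividing $q+1$ for some power $q$ of $p$.
Let $G=\mu_\ell$ act by group automorphisms on a supersingular abelian variety $A$ of dimension $g\geq 1$, with finite fixed scheme.
Then $A/G$ is a Frobenius retract of $\PP^N$ for $N=g+(\ell-1)/2$.
If the $\ell$-th cyclotomic field has class number one, then $A/G$ is purely inseparably unirational.
\end{theorem}

\proof
Let $\zeta$ generate $G$, and let $O=\ZZ[G]/(1+\zeta+\ldots+\zeta^{\ell-1})$ be the ring of cyclotomic integers.
It acts on $A$, because $1-\zeta$ is an isogeny.
The number $m=q-1$ is prime to $\ell$. For this choice, Lemma \ref{jacobian} shows that $J$ is supersingular of dimension $(\ell-1)/2$.
The characteristic polynomial of $\zeta$ on $J$ is therefore the $\ell$-th cyclotomic polynomial.
For each prime $l'\neq p$, the ring $O\otimes\ZZ_{l'}$ is a product of discrete valuation rings,
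so the Tate module $T_{l'}J$ is free of rank one over it.

The map $\Hom(J,A)\otimes\ZZ_{l'}\ra\Hom(T_{l'}J,T_{l'}A)$ is injective with torsion-free cokernel.
Both varieties are isogenous to powers of $E$, so the ranks agree and the map is bijective.
Consequently the torsion-free $O$-module $M=\Hom_G(J,A)$ satisfies
\begin{equation}
\label{tate modules}
M\otimes_O T_{l'}J\stackrel{\simeq}{\lra} T_{l'}A\qquad\text{for all $l'\neq p$}.
\end{equation}
It is projective of rank $n=2g/(\ell-1)$.
If $M$ is free, a basis defines an equivariant homomorphism $J^n\ra A$ that is bijective on these Tate modules.
This is an isogeny of $p$-power degree, hence purely inseparable.
Theorem \ref{jacobian quotient} then shows that $A/G$ is purely inseparably unirational.

In general there is a decomposition $O^{n+1}=M\oplus M'$ with $M'$ of rank one.
The corresponding idempotents give an equivariant decomposition $J^{n+1}=A'\times B$, and the projection onto $M$
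defines an equivariant homomorphism $\pi:J^{n+1}\ra A$ that vanishes on $B$.
By \eqref{tate modules}, its restriction to $A'$ is an isogeny of $p$-power degree.
So there is an equivariant isogeny $i:A\ra A'$ with $\pi\circ i=p^e$ for some $e\geq 0$.

Since $A$ and $B$ are equivariantly isogenous to $J^n$ and $J$, there is an equivariant surjective homomorphism $\psi:A\ra B$.
For $\lambda\in\ZZ$, the maps $(i,\lambda\psi)$ descend to morphisms
$s_\lambda:A/G\ra J^{n+1}/G$. Their compositions with the map induced by $\pi$ are induced by $p^e$, hence purely inseparable.
Their images form a dense set, because the multiples of the generic point of $B$ are Zariski dense in $B\otimes k(B)^\alg$.
Indeed, the identity component of their closure is an abelian subvariety, thus defined over $k$, and it contains
a non-zero multiple of the generic point.
The assertion now follows from Theorem \ref{jacobian quotient} and Proposition \ref{criterion}.
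\qed

%===========================================================
\end{document}
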